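\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
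\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\begin{document}

\title[Variation of adjoint foliated structures]{Variation of adjoint foliated structures without algebraic integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ff$ be a log canonical foliation of any rank on a klt projective variety $X$. We prove that the pseudo-effective divisors among $tK_\Ff+(1-t)K_X$, $0\le t\le 1$, have minimal models, and that finitely many models suffice. The big ones with $t<1$ have finitely many ample models. The foliation need not be algebraically integrable. The main step is the termination of the MMP with scaling for log canonical foliations with pseudo-effective canonical divisor.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\Cc$.

Let $\Ff$ be a foliation on a klt projective variety $X$, and let $K_t:=tK_\Ff+(1-t)K_X$ be the canonical divisor of the adjoint foliated structure $(X,\Ff,t)$. Cascini, Liu, Meng, Svaldi and Xie \cite[Theorem 1.1]{CLMSX25} showed that if $\Ff$ is canonical and algebraically integrable and $K_\lambda$ is big, then the divisors $K_t$ have finitely many ample models as $t$ runs over $[\max\{\epsilon,0\},1)$, for some $\epsilon<\lambda$. Their proof uses the family of leaves twice: to run the MMP \cite{Cas+24,Cas+25}, and to find a minimal model of $K_\Ff$, which keeps the walls from accumulating at $t=1$.

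We remove algebraic integrability. We also allow log canonical singularities and treat the whole range of parameters. For minimal models, no bigness is needed.

\begin{thm}\label{thm: main}
Let $X$ be a klt projective variety and $\Ff$ an lc foliation on $X$. Assume that the closed interval $I:=\{t\in[0,1]\mid K_t\text{ is pseudo-effective}\}$ is not empty. Then there are rational numbers
$$\min I=t_1<t_2<\dots<t_m=\max I$$
such that the partition $\Pi$ of $I$ into the points $\{t_i\}$ and the intervals $(t_i,t_{i+1})$ has the following properties.
\begin{enumerate}
\item For each $\mathcal P\in\Pi$, one birational contraction $X\dashrightarrow X_{\mathcal P}$ to a $\Qq$-factorial klt variety is a minimal model of $K_t$ for all $t\in\mathcal P$.
\end{enumerate}
Suppose in addition that $K_\lambda$ is big for some $\lambda\in[0,1]$. Then $t_m=1$ and $K_t$ is big for $t\in(t_1,1)$. Let $\Pi^\circ$ be the set of those $\mathcal P\ne\{1\}$ on which $K_t$ is big.
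\begin{enumerate}
\item[(2)] For $\mathcal P\in\Pi^\circ$ the minimal model in (1) is good, and one map $\psi_{\mathcal P}\colon X\dashrightarrow Z_{\mathcal P}$ is the ample model of $K_t$ for all $t\in\mathcal P$.
\item[(3)] If $\mathcal P,\mathcal Q\in\Pi^\circ$ and $\mathcal Q\subset\partial\mathcal P$, then $\psi_{\mathcal Q}$ is the composite of $\psi_{\mathcal P}$ with a unique contraction $Z_{\mathcal P}\to Z_{\mathcal Q}$.
\end{enumerate}
\end{thm}

The point $t=1$ has to be left out of (2), because a nef and big $K_\Ff$ need not be semi-ample, even on a surface \cite{McQ08}. We deduce Theorem \ref{thm: main} from the following result.

\begin{thm}\label{thm: mmp}
Let $X$ be a $\Qq$-factorial klt projective variety, $\Ff$ an lc foliation on $X$, and $t\in[0,1]$. If $K_t$ is pseudo-effective, then a $K_t$-MMP with scaling of an ample divisor exists, and every such MMP terminates. In particular, $\Ff$ has a minimal model if $K_\Ff$ is pseudo-effective.
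\end{thm}

Beyond the algebraically integrable case, minimal models of foliations have been constructed on surfaces and threefolds \cite{McQ08,CS20,CS21}, in rank one \cite{McQ05}, and for smooth corank one foliations of general type \cite{CS26}. Corank one adjoint foliated structures on threefolds are treated in \cite{Adj26}.

For $T_\Ff=T_X$, Theorem \ref{thm: mmp} is the existence of minimal models of klt varieties, recently obtained in the preprint \cite{OAI26}; see also \cite{HW26}. We use the main local theorem of that preprint, stated as Theorem \ref{thm: phase} below, and we do not reprove it. Lemmas \ref{lem: countable} and \ref{lem: criterion} adapt the way it is applied there. Sections \ref{sec: models} and \ref{sec: centers} are independent of it.

That method needs a lower bound for the log discrepancies of the ambient varieties, and a $K_\Ff$-flip can lower them. We show that such a flip must meet one of finitely many lc centers of $\Ff$. This is a form of Bott vanishing, which plays a similar role in \cite{CS26}. We then argue by induction, following the pattern of Shokurov's special termination. The flips themselves come from a comparison between the fixed divisors of log canonical and of foliated log canonical linear systems (Theorem \ref{thm: fixed}), suggested by the theorem of Campana and P\u{a}un \cite{CP19}.

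\begin{ques}
Is the number $m$ in Theorem \ref{thm: main} bounded when $(X,\Ff)$ moves in a bounded family? Can Theorem \ref{thm: phase} be avoided when $\Ff$ is canonical and of general type?
\end{ques}

\noindent\textit{Structure of the paper.} Section \ref{sec: prelim} fixes the notation. Section \ref{sec: models} constructs the MMP, and Section \ref{sec: centers} studies lc centers. Theorem \ref{thm: mmp} is proved in Section \ref{sec: termination}, and Theorem \ref{thm: main} in Section \ref{sec: finiteness}.

\section{Preliminaries}\label{sec: prelim}

The results of \cite{BCHM10} on pairs and of \cite{Laz04} on multiplier ideals are used without further comment.

\subsection{Notation}

Varieties are quasi-projective, $n=\dim X$, and $K=\Cc(X)$. Valuations are real, trivial on $\Cc$, and have a center on the variety at hand. We write $\fa_m(v)=\{f\mid v(f)\ge m\}$, and $A_X$ for the log discrepancy function \cite{JM12}. If $X$ is klt, the sets $\{A_X\le C\}$ are compact for pointwise convergence. The functions $A_X$ of two klt models related by a proper birational map are bounded by multiples of each other. The pullbacks of an $\Rr$-Cartier divisor $L$ form a b-divisor $\overline L$.

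For $L$ big over a base $U$, put $\sigma_v(L)=\inf\{v(\Theta)\mid 0\le\Theta\sim_{\Rr,U}L\}$ and $N_\sigma(L)=\sum\sigma_P(L)P$. The function $\sigma_v$ is convex and continuous on big classes, and $N_\sigma(L+B)=N_\sigma(L)+B$ if $B\geq0$ is supported on $N_\sigma(L)$ \cite[Chapter III]{Nak04}.

\begin{lem}\label{lem: approx}
Let $X$ be klt and $\eta>0$.
\begin{enumerate}
\item If $\fa_\bullet$ is a graded sequence of ideals and $m$ is sufficiently divisible, then $v(\fa_m)/m\le v(\fa_\bullet)+\eta A_X(v)$ for all divisorial $v$.
\item If $L$ is big$/U$, then $\pi^*L=M+F$ on some resolution $\pi$, where $M$ is semi-ample and big$/U$, $F\ge0$, and $v(F)\le\sigma_v(L)+\eta A_X(v)$ for all divisorial $v$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $X$ is smooth. Take $s>1/\eta$, and $m$ such that $\Jj:=\Jj(\fa_\bullet^s)=\Jj(\fa_m^{s/m})$. Then $\frac smv(\fa_m)-A_X(v)\le v(\Jj)\le sv(\fa_\bullet)$, which gives (1). For (2), choose a $\Qq$-divisor $L'$ close to $L$ with $L-L'$ ample. By convexity, $\sigma_v(L')-\sigma_v(L)$ is at most a small multiple of $A_X(v)$. Now apply (1) to the base ideals of $L'$.
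\end{proof}

\subsection{Adjoint foliated structures}

Fix a generator $\xi\in\bigwedge^r_K\Der K$ of the determinant of $\Ff$ at the generic point, and put $K_\Ff=-\operatorname{div}\xi$ on every model. For any $p$-vector $\zeta$, write $\zeta(f_1,\dots,f_p)=\zeta(df_1\wedge\dots\wedge df_p)$ and
$$\ell_\zeta(v):=\sup_{f_i\in K^*}\Big(\sum v(f_i)-v(\zeta(f_1,\dots,f_p))\Big).$$
This is lower semicontinuous in $v$. If $v$ is monomial on a log smooth pair, then $-\ell_\zeta(v)$ is the least value of a coefficient of $\zeta$ in a logarithmic frame. So for a prime divisor $P$ we have $\ell_\xi(P)=\mult_PK_\Ff+\epsilon_\Ff(P)$, where $\epsilon_\Ff(P)$ is $0$ if $P$ is invariant and $1$ otherwise. In the same way an $n$-vector $\xi_X$ defines $K_X$, and $A_X(v)=\ell_{\xi_X}(v)-v(K_X)$.

\begin{defn}
Let $X$ be $\Qq$-factorial klt. An \emph{adjoint divisor} is a divisor $G=aK_X+bK_\Ff+\Theta$ with $a,b\ge0$ and $\Theta\ge0$. Put $A_G(v):=a\ell_{\xi_X}(v)+b\ell_\xi(v)-v(G)$. We call $G$ \emph{lc} if $A_G\ge0$, and \emph{uniformly klt} if $A_G\ge\epsilon A_X$ for some $\epsilon>0$, on all divisorial valuations.

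An \emph{lc foliated pair} $(X,D)$ consists of such an $X$ and an integral divisor $D\ge K_\Ff$ that is lc, with $(a,b)=(0,1)$. An \emph{lc place} is a non-trivial valuation with $A_X(v)<\infty$ and $A_D(v)=0$. The closure of its center is an \emph{lc center}. A \emph{crepant model} is a projective birational morphism $\pi\colon Y\to X$ such that $(Y,\pi^*D)$ is an lc foliated pair.
\end{defn}

Thus $\Ff$ is lc exactly when $(X,K_\Ff)$ is an lc foliated pair. In that case $K_t$ is uniformly klt for $t<1$. A $\Qq$-factorial klt model that extracts only lc places is crepant.

\begin{lem}\label{lem: valuations}
Let $X$ be $\Qq$-factorial klt.
\begin{enumerate}
\item If $a+b=1$, then $A_G\le A_X$ on divisorial valuations.
\item If $A_X(w)<\infty$, then there are divisorial valuations with the same center as $w$ on which $A_X$, $\ell_\xi$, and any finitely many ideals take values arbitrarily close to their values on $w$.
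\end{enumerate}
\end{lem}
\begin{proof}
(1) On a local quasi-\'etale cover where $K_X$ and $K_\Ff$ are trivial, contract a volume form with a generator of $\det T_\Ff$. The logarithmic order of the resulting reflexive form along $v$ is $A_X(v)-A_{K_\Ff}(v)$. It is non-negative because reflexive forms on klt varieties extend to resolutions \cite{GKKP11}.

(2) Choose $f_1,\dots,f_n$ that compute $\ell_{\xi_X}(w)$ up to an error $<\eta$. If they do the same for $v$, then by Cramer's rule the derivations dual to the $d\log f_i$ have $\ell(v)\le\eta$. Hence $\ell_\xi(v)$ is within $r\eta$ of $-\min_Jv(\xi(d\log f_J))$. Now retract $w$ to a log resolution of the functions and ideals involved and of the center. This does not increase $A_X$. Finally, perturb the weights to rational ones.
\end{proof}

\subsection{The phase theorem}

\begin{thm}[{\cite[Theorem 3.1]{OAI26}; see also \cite[Theorem 4.1]{HW26}}]\label{thm: phase}
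Let $(V_j,o_j)$ be a sequence of Gorenstein klt germs of fixed dimension at closed points. Let $\gamma_j$ be an automorphism of finite order of $(V_j,o_j)$ with a semi-invariant generator of the canonical sheaf. After passing to a subsequence, there are $C>0$, an integer $\ell>0$, and divisorial valuations $w_j$ centered at $o_j$ with $A_{V_j}(w_j)\le C$, such that
$$w_j(h)\equiv\ell\alpha\pmod\Zz\quad\text{whenever }h\in\Cc(V_j)^*\text{ and }\gamma_j^*h=e^{2\pi i\alpha}h.$$
\end{thm}

The references assume that the dimension is at least $2$. The case of curves is immediate.

\section{Models of adjoint foliated structures}\label{sec: models}

\subsection{Fixed divisors}

The proof of the next theorem combines mass concentration \cite{DP04}, an auxiliary Monge--Amp\`ere equation as in \cite{GPT23}, and the regularization of \cite{Gue16}. Step 2 is a Fujita approximation that also controls the canonical class. Such approximations were proposed by Li \cite{Li23}, and we recall that Trusiani has constructed them. We prove the version that we need.

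\begin{thm}\label{thm: fixed}
Let $W\to U$ be projective, $\Ff$ a foliation on $W$, and $(W,B+\Gamma)$ a log smooth lc pair with $B$ reduced and $\lfloor\Gamma\rfloor=0$. Let $B^{\rm ninv}$ be the non-invariant part of $B$ and let $M$ be nef$/U$. Assume that
$$Q':=K_W+B+\Gamma+M\quad\text{and}\quad Q:=K_\Ff+B^{\rm ninv}+\Gamma+M$$
are big$/U$. If $E$ is a component of $B$ with $\sigma_E(Q')=0$, then $\sigma_E(Q)=0$.
\end{thm}

\begin{proof}
\step{1} We may add an arbitrarily small ample divisor to $M$. So we may assume that $M$ is ample, that $M$ and $\Gamma$ are rational, and that $Q'\sim_{\Qq,U}\Psi+(\text{ample})$, where $\Psi\ge0$ contains all components of $B-E$ but not $E$. After compactifying and adding to $M$ the pullback of a sufficiently ample divisor, we may assume that $U$ is a point. Put $\sigma:=\sigma_E(Q)$.

Fix K\"ahler forms $\omega_W$ and $\omega_M\in c_1(M)$, and smooth metrics on all line bundles on $W$. For a suitable smooth volume form $dV$ and some $\beta_0>0$, the measures $\nu_\beta:=|s_E|^{2\beta}|s_\Psi|^2|s_{B+\Gamma}|^{-2}dV$ satisfy
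$$\Ric\nu_\beta\le\omega_M+[B+\Gamma-\Psi-\beta E]\qquad(0<\beta\le\beta_0).$$
Here $\Ric\nu=-dd^c\log\nu$ and $dd^c=\frac i{2\pi}\partial\bar\partial$. Take a small polydisc at a general point of $E$, with $E=\{z=0\}$, and let $U_\beta$ be its subset $\{e^{-2/\beta}<|z|^2<e^{-1/\beta}\}$. The mass of $\beta\nu_\beta$ is bounded, and $\beta\nu_\beta(U_\beta)\ge c_0>0$.

We will choose four parameters in this order: $\epsilon$ small, $\beta$ small, $m$ large and divisible, and $\delta$ small. The letters $c,C$ denote positive constants independent of all four.

\step{2} We construct a log resolution $\pi\colon Y\to W$ of $B+\Gamma+\Psi$ and a divisor $Z\ge0$ such that $\alpha:=\pi^*(Q+\frac2mA)-Z$ is ample, for a fixed ample divisor $A$, and
\begin{equation}\label{eq: fujita}
\alpha^n\ge\vol Q,\qquad\mult_EZ\ge\sigma-\tfrac1m,\qquad\lim_{m\to\infty}\alpha^{n-1}\cdot\Xi=0,
\end{equation}
where $\Xi:=Z+\sum_{F\subset\Exc\pi}A_W(F)F$.

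Let $\Jj_m=\Jj(\|mQ\|)$, and let $\mathcal I$ be the ideal of $\mathbf B_+(Q)$. Choose $A$ sufficiently ample, so that $\mathcal I(A)$ and all $\Jj_m(mQ+A)$ are globally generated. Let $\fc$ be the base ideal of $|m_0Q-K_W-(n+2)A|$, with $m_0$ chosen so that $V(\fc)=\mathbf B_+(Q)$. Let $\pi$ also resolve $\Jj_m$ and $\fc$, with divisors $Z_m$ and $Z_\fc$. The divisor $L_m:=\pi^*(Q+\frac1mA)-\frac1mZ_m$ is semi-ample. Since $m\sigma_F(Q)-A_W(F)\le F(\Jj_m)\le m\sigma_F(Q)$ for all $F$, we have $L_m^n\ge\vol Q$.

Let $F$ be exceptional or a component of $Z_m$, with $L_m^{n-1}\cdot F>0$. Its center lies in $V(\Jj_m)\subset V(\fc)$. Take general sections $s_1,\dots,s_n$ of $\Jj_m(mQ+A)$, $h_1$ of $\mathcal I(A)$, and $h_0$ of $A$. Then
$$s_1^nh_0^2\,d(s_2/s_1)\wedge\dots\wedge d(s_n/s_1)\wedge d(h_1/h_0)$$
is a section of $K_W+nmQ+(n+2)A$ of order exactly $nF(\Jj_m)+F(\mathcal I)-A_W(F)$ along $F$. Any such section has order at least $nm\sigma_F(Q)-F(\fc)$. So $A_W(F)\le2F(\fc)$. We also have $F(\Jj_m)/m\le F(\fc)$.

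By Siu's inequality, for small $\tau>0$,
$$\vol\big(\pi^*(Q+\tfrac1mA)+\tau Z_\fc\big)\ge\vol Q+n\tau L_m^{n-1}\cdot Z_\fc-C\tau^2.$$
As $Z_\fc$ lies over $\mathbf B_+(Q)$, we have $\vol(\pi^*Q+\tau Z_\fc)=\vol Q+o(\tau)$ by \cite{BFJ09}. Hence $L_m^{n-1}\cdot Z_\fc\to0$. We obtain \eqref{eq: fujita} by adding a very small exceptional divisor to $Z_m/m$.

\step{3} We regularize. Give $Y$ the orbifold structure of order $k\gg0$ along $\pi^{-1}_*B+\Exc\pi$, and fix an orbifold K\"ahler form $\omega_Y\in\alpha$. Then $\xi$ is a holomorphic $r$-vector on the orbifold with values in $\pi^*(K_\Ff+B^{\rm ninv})+\sum A_W(F)F$. On the orbifold, $\Ric\nu_\beta$ is the sum of a smooth form $\le\pi^*\omega_M$ and of $[\pi^*\Gamma-\Psi_\beta]$, for some divisor $\Psi_\beta\ge0$.

For an effective orbifold divisor $\Theta=\sum c_PP$, put $\zeta_\Theta=\sum c_P\log(1+\delta|s_P|^{-2})$. The form $[\Theta]_\delta:=[\Theta]+dd^c\zeta_\Theta$ is smooth and $\ge-e_\delta\omega_Y$. Here and below, $e_\delta$ denotes a multiple of $\sum_P\delta/(|s_P|^2+\delta)$ by a factor independent of $\delta$. Define smooth orbifold volume forms
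$$\nu:=e^{\zeta_{\Psi_{\beta_0}}-\zeta_{\pi^*\Gamma}}\nu_{\beta_0},\qquad\nu':=e^{\zeta_{\Psi_\beta}-\zeta_{\pi^*\Gamma}}\beta\nu_\beta.$$
As $\delta\to0$ they converge to $\nu_{\beta_0}$ and $\beta\nu_\beta$ in $L^p(Y)$, for some $p>1$. Their Ricci forms are at most $S:=\pi^*\omega_M+[\pi^*\Gamma]_\delta+e_\delta\omega_Y\ge0$. The same then holds for every positive combination of them.

Yau's theorem holds on orbifolds \cite{Fau19}. So there are K\"ahler forms $\omega,\omega_1\in\alpha$ such that $\omega^n$ is a constant multiple of $\nu+\epsilon^{n+1}\nu'$ and $\omega_1^n$ is a constant multiple of $\nu'$. Both constants lie between $c$ and $C$. By \cite{Kol98}, the potential of $\omega$ relative to $\omega_Y$ stays bounded as $\delta\to0$. By the Chern--Levine--Nirenberg inequality, so does $\int\big|\log|s_P|\big|\,\omega_Y\wedge\omega^{n-1}$. Thus $\int e_\delta\omega_Y\wedge\omega^{n-1}\to0$. By \eqref{eq: fujita}, the mass of the positive measure
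$$\lambda:=([\Xi]_\delta+e_\delta\omega_Y)\wedge\omega^{n-1}$$
can therefore be made as small as we like, once $\epsilon$ and $\beta$ are fixed.

\step{4} We apply a maximum principle. Let $\theta_Q\in c_1(Q)$ be the sum of $\omega_M$ and the curvature form of $K_\Ff+B^{\rm ninv}+\Gamma$, and let $\omega_A\in c_1(A)$ be K\"ahler. Write
$$\omega+[Z]=\pi^*(\theta_Q+\tfrac2m\omega_A+dd^c\varphi),\qquad\sup\varphi=0,$$
and define $\varphi_i$ from $\omega_i$ in the same way. These functions are $C\omega_W$-plurisubharmonic, so they are bounded in $L^1(W)$. Moreover, $\varphi\le(\sigma-\frac1m)\log|s_E|^2+C$. Put
$$u:=\log|\xi|_\omega^2+\log|s_\Gamma|^2+\zeta_{\pi^*\Gamma}-\zeta_\Xi-3\varphi.$$
Since $\Ric\omega\le S$ and $S\geq0$, the Ricci curvature acts on $\bigwedge^rT$ with eigenvalues at most $\tr_\omega S$. The function $u+2\varphi$ is smooth away from the zeros of $\xi$, where it tends to $-\infty$. The Bochner formula gives
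$$dd^c(u+2\varphi)\wedge\omega^{n-1}\ge-\omega^n-\lambda.$$

We have $|\xi|^2_\omega\le C(\tr_{\omega_W}\omega)^r$ and $\int\omega\wedge\omega_W^{n-1}\le C$. So there is a number $s$, independent of the parameters, with $\nu\{u\ge s\}<4^{-n}\nu(Y)$. Choose a smooth function $0<f\le1$ that equals $1$ on $\{u\ge s\}$ and satisfies $\int f\nu=4^{-n}\nu(Y)$. Let $\omega_2\in\alpha$ be the K\"ahler form with $\omega_2^n$ proportional to $f\nu$. As $\epsilon$ is small, $\omega_2^n+\epsilon^n\omega_1^n\ge4^n\omega^n$ on $\{u\ge s\}$. Put $w:=u+(2-\epsilon)\varphi_2+\epsilon\varphi_1\le u$. On $\{w\ge s\}$, the inequality of arithmetic and geometric means gives
$$dd^cw\wedge\omega^{n-1}\ge(\omega_2+\epsilon\omega_1-3\omega)\wedge\omega^{n-1}-\lambda\ge\omega^n-\lambda.$$
Take a smooth convex function $\chi$ with $\chi'=0$ on $(-\infty,s]$ and $\chi'=1$ on $[s+1,\infty)$. From $\int dd^c\chi(w)\wedge\omega^{n-1}=0$ we get
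\begin{equation}\label{eq: level}
\int_{\{w>s+1\}}\omega^n\le\lambda(Y).
\end{equation}

\step{5} Each of the following holds on $U_\beta$ outside a set of $\nu'$-measure less than $c_0/6$. The constant $C_\epsilon$ depends only on $\epsilon$.
\begin{itemize}
\item $w\le s+1$. This follows from \eqref{eq: level}.
\item $\zeta_\Xi\le1$. This holds because $\delta$ is small.
\item $\varphi_1\ge-C/\beta$. Indeed, the mean of a local plurisubharmonic potential over $\{|z|=\text{const}\}$ is convex in $\log|z|$, with uniformly bounded slope.
\item $\log|\xi|^2_\omega\ge2r\log\beta-C_\epsilon$. Indeed, let $\omega_{\log}$ be the flat metric on the logarithmic tangent bundle of the polydisc, for which $|\xi|\geq c$. The positive current $C\omega_W+dd^c|s_E|^{2\beta}$ dominates $c\beta^2\omega_{\log}$ on $U_\beta$. So $\int_{U_\beta}(\tr_\omega\omega_{\log})\,\omega^n\le C\beta^{-2}$.
\item $\varphi_2\ge\epsilon\varphi_1+(1-\epsilon)\varphi-C_\epsilon$. Indeed, on the set where this fails, the comparison principle gives $\epsilon^n\int\omega_1^n\le\int\omega_2^n\le C\nu\{\varphi_2<-C_\epsilon\}$.
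\end{itemize}
At a point of $U_\beta$ where all five hold, we find
$$\frac{\sigma-2/m}\beta-C\le-\varphi\le\frac{3C\epsilon}\beta+2r\log\frac1\beta+C_\epsilon.$$
Letting $m\to\infty$ and then $\beta\to0$ gives $\sigma\le3C\epsilon$. Hence $\sigma=0$.
\end{proof}

\subsection{Running the MMP}

In this subsection $X$ is $\Qq$-factorial klt and $X\to U$ is projective.

\begin{thm}\label{thm: boundary}
Let $G$ be a uniformly klt adjoint divisor that is big$/U$. Then there are $N>0$ and a big$/U$ divisor $\Delta\ge0$ with $K_X+\Delta\sim_{\Rr,U}NG$, such that
$$A_{X,\Delta}(P)+N\sigma_P(G)>0$$
for all prime divisors $P$ on some log resolution of $(X,\Delta)$. In particular, if $G$ is nef$/U$, then $(X,\Delta)$ is klt and $G$ is semi-ample$/U$.
\end{thm}
\begin{proof}
Rescale so that $a+b=1$, and let $A_G\ge\epsilon A_X$. Put $L_N=NG-K_X$, and fix $N_0$ with $L_{N_0}$ big$/U$. For $N\gg N_0$ and small $\eta$, write $\pi^*L_N=M+F$ on a log resolution $W$ as in Lemma \ref{lem: approx}(2). We may assume that $M-(n+2)\pi^*A$ is big$/U$ for a very ample divisor $A$. Let $B+\Gamma$ be the sum of $\Exc\pi$ and the non-exceptional part of $F$ with its coefficients truncated at $1$, and let $B$ be its reduced part.

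Jacobians of sections of $A$ show that the divisors $Q'$ and $Q$ of Theorem \ref{thm: fixed} are big$/U$. We have
$$Q'=N\pi^*G+\sum_{P\subset B}\big(A_X(P)-P(F)\big)P.$$
Suppose that $\sigma_E(Q')=0$ for a component $E$ of $B$. Then $\sigma_E(aQ'+bQ)=0$ by Theorem \ref{thm: fixed}. The divisor $aQ'+bQ$ has pushforward at most $L_{N+1}$, and its coefficient along $E$ is $E(L_{N+1})+A_G(E)-E(F)$. Hence $\sigma_E(L_{N+1})\le E(F)-A_G(E)$. The function $N\mapsto\sigma_E(L_N)$ is convex and non-negative, so
$$\epsilon A_X(E)\le\sigma_E(L_N)-\sigma_E(L_{N+1})+\eta A_X(E)\le\frac{\sigma_E(L_{N_0})}{N-N_0}+\eta A_X(E).$$
This is impossible, since $\sigma_E(L_{N_0})\le CA_X(E)$ with $C$ independent of $E$.

So $B$ is supported on $N_\sigma(Q')$. Take $\tau$ with $Q'+\tau B\ge N\pi^*G$. For $P\subset B$ we get
$$0<\sigma_P(Q')=\sigma_P(Q'+\tau B)-\tau\le N\sigma_P(G)+A_X(P)-P(F).$$
We may take $\Delta=\pi_*(F+M')$, where $M'\sim_{\Rr,U}M$ is general with small coefficients.
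\end{proof}

\begin{thm}\label{thm: run}
Let $G$ be an lc adjoint divisor that is pseudo-effective$/U$, and let $H$ be an ample divisor. Then a $G$-MMP$/U$ with scaling of $H$ exists. In any such MMP, the varieties are $\Qq$-factorial klt and the contractions are birational and of Fano type. If the MMP is infinite, then its scaling numbers $\lambda_i$ tend to $0$.
\end{thm}
\begin{proof}
For $\lambda>0$, write $\lambda H\sim_\Rr\delta K_X+\Theta$ with $\delta>0$ small and $\Theta$ general and ample. This exhibits $G+\lambda H$ as a uniformly klt adjoint divisor. It stays so on $X_i$ for $\lambda\le\lambda_i$, because log discrepancies do not decrease. By Theorem \ref{thm: boundary}, a multiple of $G_i+\lambda_iH_i$ is the log canonical divisor of a klt pair with big boundary. The same then holds for $G_i+\lambda H_i$ when $\lambda$ is slightly smaller. This gives the next step, with the stated properties.

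Suppose that the MMP is infinite and $\lambda_i\to\lambda>0$. Apply Theorem \ref{thm: boundary} to $G+\lambda H$ on $X$, and put $\Delta^i=\Delta+N(\lambda_i-\lambda)H$ with $H$ general. The image of $(X,\Delta^i)$ on $X_i$ has log discrepancies $A_{X,\Delta^i}(v)+N\sigma_v(G+\lambda_iH)$. By continuity of $N_\sigma$ on the log resolution, this image is klt for $i\gg0$. All later varieties in the MMP are weak lc models of klt pairs with big boundaries in a fixed compact segment. There are finitely many of these by \cite{BCHM10}, a contradiction.
\end{proof}

From now on, a \emph{step} $X\dashrightarrow X^+$ is the flip or divisorial contraction given by a birational extremal contraction $X\to Z$ of Fano type. If it is $G$-negative, then $\Phi:=\overline G-\overline{G^+}$ is effective, and its support is the whole preimage of the exceptional locus.

\begin{lem}\label{lem: length}
If $K_t$ is lc, then the extremal ray of any step contains a curve $C$ with $K_t\cdot C\ge-3n$.
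\end{lem}
\begin{proof}
Put $G=K_t$. We may assume that the step is $G$-negative. Write $K_X\equiv_Z-kG$. If $k\le-1$, we use the bound $2n$ for the length of a $K_X$-negative ray. Otherwise, Lemma \ref{lem: valuations}(1) gives
$$A_X-(k+1)\Phi=A_{X^+}-\Phi\ge A_{G^+}-\Phi=A_G\ge0.$$
So for small $\delta>0$ and general $0\le\Delta\sim_{\Rr,Z}(1-\delta)(k+1)G$, the pair $(X,\Delta)$ is klt. We apply the same bound to $K_X+\Delta\equiv_Z(1-\delta(k+1))G$.
\end{proof}

The next lemma replaces \cite[Lemma 4.4]{CLMSX25}. Its last step is a standard argument for generalized pairs; cf.\ \cite{Bir19}.

\begin{lem}[Lifting a step]\label{lem: lift}
Let $(X,D)$ be an lc foliated pair, $X\dashrightarrow X^+$ a $D$-negative step over $Z$, and $Y\to X$ a crepant model. Then finitely many $D$-negative steps over $Z$ lead from $Y$ to a crepant model of $X^+$.
\end{lem}
\begin{proof}
Run an MMP$/Z$ with scaling on $Y$, with models $(Y_j,D_j)$. By the negativity lemma, $\Phi_j:=\overline{D_j}-\overline{D^+}\ge0$. It suffices to show that $\Phi_j=0$ for some $j$. This is clear if the MMP terminates, so assume that $\lambda_j\to0$.

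On a common resolution of $Y$ and $X^+$ we have $N_\sigma(D+\lambda_jH)\to\Phi$. So, given a small $\eta>0$, for $j\gg0$ we have
$$\Phi-\Phi_j=\overline{D_0}-\overline{D_j}\ge(1-\eta)\Phi.$$
Thus $\Phi_j\le\eta\Phi$, and $\Phi_j$ is exceptional over $Y_j$. Also $A_{Y_j}\ge A_{D_j}\ge(1-\eta)\Phi$.

Let $p$ be the Cartier index of $D^+$. For $\eta$ small we get $A_{Y_j}>3np\,\Phi_j$. Let $\pi\colon W\to Y_j$ be a log resolution that dominates $X^+$. Over $Y_j$, the divisor $K_W+(1-\delta)\Exc\pi+3np\,\overline{D^+}_W$ is equivalent to an effective divisor with support $\Exc\pi$, if $\delta>0$ is small. So its MMP$/Y_j$ ends with $Y_j$. By the bound on lengths of extremal rays, this MMP is $\overline{D^+}$-trivial. Hence $\overline{D^+}$ descends to $Y_j$, and $\Phi_j=0$.
\end{proof}

\begin{lem}\label{lem: dlt}
Let $(X,D)$ be an lc foliated pair and $E$ a reduced divisor whose components are lc places. Then there is a crepant model $\pi\colon Y\to X$, which is an isomorphism over the snc locus of $(X,E)$, such that $(Y,\pi_*^{-1}E+\Exc\pi)$ is dlt and all exceptional divisors are lc places.
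\end{lem}
\begin{proof}
Take a log resolution $W$ that is an isomorphism over the snc locus. Let $B$ be the sum of the strict transform of $E$ and the exceptional divisors. An MMP$/X$ for $K_W+B$ gives a dlt modification $Y$ \cite[Theorem 1.34]{Kol13}. If $F\subset B$ survives on $Y$, then $\sigma_F(K_W+B)=0$ over $X$. By Theorem \ref{thm: fixed}, $\sigma_F\big(\sum_{P\subset B}A_D(P)P\big)=0$. This divisor is effective and exceptional, so $A_D(F)=0$.
\end{proof}

\section{Log canonical centers}\label{sec: centers}

Throughout this section, $(X,D)$ is an lc foliated pair.

\subsection{Valuations from filtrations}

Let $R$ be a normal domain, essentially of finite type over $\Cc$. Let $\zeta$ be a regular $p$-vector on $R$ that defines a foliation. Choose $f_1,\dots,f_p$ with $J=\zeta(f)\ne0$, and let $\partial_i$ be the commuting tangent vector fields with $\partial_if_j=\delta_{ij}$. The \emph{Wronskian} of $\binom{k+p}p$ functions is
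$$W_k(g_\bullet):=J^{d}\det(\partial^\alpha g_j/\alpha!)_{|\alpha|\le k},\qquad d:=\sum_{|\alpha|\le k}\alpha_1.$$
By the chain rule, it does not depend on $f$. It preserves $R$, as one checks in codimension one. Also $W_k((f^\alpha)_{|\alpha|\le k})=\zeta(f)^d$.

A \emph{filtration} is a function $\chi\colon R\to[0,\infty]$, zero on $\Cc^*$, with $\chi(f+g)\ge\min\{\chi(f),\chi(g)\}$ and $\chi(fg)\ge\chi(f)+\chi(g)$. We say that $\zeta$ has \emph{order $\le a$} for $\chi$ if
$$\chi(W_k(g_\bullet))\ge\sum\chi(g_j)-da\quad\text{for all $k$ and all $g_j\in R$.}$$
For a valuation $v$ with $\ell_\zeta(v)<\infty$, the order is at most $\ell_\zeta(v)$. To see this, take $f$ that nearly computes $\ell_\zeta(v)$ and express $W_k$ through the derivations $f_i\partial_i$.

The following argument is modeled on the proof that the spectrum of a Banach ring is not empty \cite[Theorem 1.2.1]{Ber90}.

\begin{lem}\label{lem: shilov}
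Let $\zeta_1,\dots,\zeta_l$ be as above, and assume that they include generators of $\Der R$. Let $\chi$ be a filtration for which $\zeta_j$ has order $\le a_j$. Assume that $\hat\chi(f):=\lim\chi(f^m)/m$ is finite for $f\ne0$. Then there is a valuation $w\ge\chi$ with $\ell_{\zeta_j}(w)\le a_j$ for all $j$. In particular, $w$ has finite log discrepancy.
\end{lem}
\begin{proof}
Apply $W_k$ to $(f^\alpha)$ and let $k\to\infty$. This shows that the filtration $\chi'=\hat\chi$ satisfies
\begin{equation}\label{eq: bound}
\chi'(f^m)=m\chi'(f),\qquad\chi'(\zeta_j(f_1,\dots,f_p))\ge\sum\chi'(f_i)-a_j.
\end{equation}
Suppose that $\chi'$ satisfies \eqref{eq: bound} and $\chi'(h)<\infty$. Then $\chi'_h(f):=\lim_k(\chi'(fh^k)-k\chi'(h))$ is a filtration $\geq\chi'$ with $\chi_h'(fh)=\chi_h'(f)+\chi'(h)$. It satisfies \eqref{eq: bound}, because
$$h^{p(k+1)}\zeta(f_\bullet)=(k+1)h^p\zeta(h^kf_\bullet)-k\,\zeta(h^{k+1}f_\bullet).$$
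Fix $g\ne0$ with $R_g$ regular. Consider the filtrations $\chi'\ge\chi$ that satisfy \eqref{eq: bound} and $\chi'(fg)=\chi'(f)+\hat\chi(g)$ for all $f$. By Zorn's lemma there is a maximal one, $w$. Then $w_h=w$ whenever $w(h)<\infty$, so $w$ is additive on products. The prime ideal $w^{-1}(\infty)$ is stable under $\Der R$ and does not contain $g$. Hence it is zero.
\end{proof}

\begin{lem}\label{lem: intersection}
Every irreducible component of the intersection of two lc centers is an lc center.
\end{lem}
\begin{proof}
Localize at the generic point of the component and pass to an index one cover of $D$. We get a local ring $R$, a regular $\xi$, and two valuations $v,v'$ with $\ell_\xi=0$. The ideals $\sum_{\alpha+\beta=\lambda}\fa_\alpha(v)\cap\fa_\beta(v')$ define a filtration $\chi\ge\max\{v,v'\}$. By multilinearity, $\xi$ has order $\le0$ for $\chi$, and every derivation has finite order. By Izumi's theorem, $v$ and $v'$ are bounded on $R$ by a multiple of a divisorial valuation centered at the closed point. Hence so is $\chi$. Lemma \ref{lem: shilov} gives the required lc place.
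\end{proof}

\subsection{Finiteness of lc centers}

\begin{prop}\label{prop: finite}
Let $E$ be a reduced divisor whose components are lc places. Let $\Sigma\subsetneq X$ be a closed set outside which $(X,E)$ is snc and $\xi\colon\Omega_X^r(\log E)\to\Oo_X(D)$ is surjective. Let $\Sigma^*$ be the union of the lc centers contained in $\Sigma$. Then $\Sigma^*$ is a finite union of lc centers. Moreover, there is $\epsilon>0$ such that $A_D(v)\ge\epsilon v(I_\Sigma)$ whenever $A_X(v)<\infty$ and the center of $v$ is not in $\Sigma^*$.
\end{prop}

\begin{proof}
\step{1} It suffices to find $C_0$ with the following property.
\begin{itemize}
\item[$(*)$] If $v$ is divisorial and $A_D(v)\le v(I_\Sigma)=1$, then some valuation $v'$ with the same center has $v'(I_\Sigma)=1$, $A_D(v')\le A_D(v)$ and $A_X(v')\le C_0$.
\end{itemize}
Indeed, $A_D$ is non-negative and lower semicontinuous on the compact set $\{v(I_\Sigma)=1,\ A_X\le C_0\}$. Its zero set is covered by finitely many open sets $\{v(I_{T_j})>0\}$, where the $T_j\subset\Sigma$ are lc centers. On the complement of these open sets, $A_D\ge\epsilon$ for some $0<\epsilon<1$. By $(*)$ and Lemma \ref{lem: valuations}(2), the required inequality holds off $\bigcup T_j$. It follows that $\Sigma^*=\bigcup T_j$.

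\step{2} We set up coordinates. The letter $C$ denotes constants independent of $v$. We may assume that $v$ is centered on one of finitely many affine charts $\Spec R$, and that $v(g)\le C$ for one of finitely many $g\in R$ with the following properties. On $\Spec R_g$ there are \'etale coordinates $x_i\in R$, some of which cut out $E$. Put $\vartheta_i=x_i\partial_{x_i}$ for those, and $\vartheta_i=\partial_{x_i}$ for the others. Then $\Ff$ is spanned by vector fields
$$\partial_b=\vartheta_b+\sum_{j>r}c_{bj}\vartheta_j\qquad(1\le b\le r,\ c_{bj}\in R_g).$$
Put $\partial=\bigwedge\partial_b$ and $\vartheta=\bigwedge\vartheta_i$. The differences $A_D-\ell_\partial$ and $A_{X,E}-\ell_\vartheta$ are rational multiples of the values of fixed units of $R_g$. For $h\in R$, derivatives of order $k$ of $h$ have value at least $-Ck$.

On $\Der K$ consider the norms $v_0(\sum c_i\vartheta_i)=\min v(c_i)$ and $v_1(e)=-\ell_e(v)$. We have $v_1\le v_0$. Let $\Lambda$ be the lattice $\{v_1\ge0\}$. Its exterior powers compute $\ell_\zeta(v)$ for all $\zeta$. Since $\ell_\partial(v)\le C$, we have $v_0-v_1\le C$ on $\Ff$. Let $N$ be the span of $\vartheta_{r+1},\dots,\vartheta_n$. It follows that the projections of $\Der K=\Ff\oplus N$ lower each norm by at most $C$.

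Choose a basis $e_1,\dots,e_r$ of $\Lambda\cap\Ff$. Choose a $v_0$-orthogonal basis $e_{r+1},\dots,e_n$ of the projection $\bar\Lambda\subset N$ of $\Lambda$. Put $m_j=v_0(e_j)$ and $m=\max m_j$. Then $v_1(e_j)\ge-C$.

\step{3} We lower $\ell_\vartheta$ when $m$ is large. Fix an integer $C_1\gg C$, and suppose that $m\ge10^{n+2}C_1$. By the pigeonhole principle, there is an integer $a\in[C_1,10^nC_1]$ such that no $m_j$ lies in $(m-10a,m-a)$. Put $J=\{j\mid m_j\ge m-a\}$, and take $\tau\in K$ with $v(\tau)=-a$. Let $\mathbb K$ be the completion of $K(s_j:j\in J)$ for the Gauss extension of $v$. We extend all lattices to $\mathbb K$. Set
$$\delta=\sum\delta_i\vartheta_i:=\tau\sum_{j\in J}s_je_j,\qquad\phi(h):=\sum_\alpha\frac{\delta_1^{\alpha_1}\cdots\delta_n^{\alpha_n}}{\alpha!}\,\vartheta_1^{\alpha_1}\cdots\vartheta_n^{\alpha_n}h.$$
As $v_0(\delta)\ge m-2a$, the series converges on $R_g$ and defines an embedding $\phi\colon K\to\mathbb K$. The discrete valuation $v'=v\circ\phi$ has the same center as $v$. It agrees with $v$ on $I_\Sigma$, on $g$, and on the units above. Its lattice, extended to $\mathbb K$, is
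$$\Lambda'=\Big\{\sum c_i\vartheta_i\ \Big|\ v\Big(\sum c_i\phi(\vartheta_ih)\Big)\ge v'(h)\text{ for all }h\Big\}.$$
Write $e(\delta)=\sum e(\delta_i)\vartheta_i$. Applying $\partial/\partial s_j$ and $e\in\Lambda$ to $\phi(h)$, we get
\begin{equation}\label{eq: chain}
\tau e_j\in\Lambda'\ \ (j\in J),\qquad e+e(\delta)\in\Lambda'\ \ (e\in\Lambda).
\end{equation}
Here $v_0(e(\delta))\ge v_1(e)+m-2a$. For $i\notin J$ we have $m_i\le m-10a$, so $e_i(\delta)$ is much smaller than $e_i$. Taking determinants in \eqref{eq: chain} gives $\ell_\vartheta(v')\le\ell_\vartheta(v)-a+C\le\ell_\vartheta(v)-1$.

We now check that $A_D$ does not increase. Let $\Lambda''$ be the lattice generated by the $\tau e_j$ with $j\in J$, and by the vectors $\zeta$ in the span of $\{e_i\}_{i\notin J}$ with $v_0(\zeta)\ge m-3a$. It contains $\{v_0\ge m\}$. For such $\zeta$ we have $v_1(\zeta)\ge6a$, and so $v_0(\zeta(\delta))\ge m+4a$. By \eqref{eq: chain} and Nakayama's lemma, $\Lambda''\subset\Lambda'$.

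Let $e=\sum c_b\partial_b\in\Lambda\cap\Ff$, and let $\phi$ and $\delta$ act on the coefficients of $\partial_b$. Modulo $\{v_0\ge m\}$ we have
$$\sum c_b\phi(\partial_b)\equiv e+e(\delta)+\zeta,\qquad\zeta:=\sum c_b\delta(\partial_b)-e(\delta).$$
The vector $\zeta$ is the projection of $[\delta,e]$ to $N$, and $v_0(\zeta)\ge m-3a$. Now $\delta\in\tau\Lambda+\Ff$, $[\tau\Lambda,\Lambda]\subset\tau\Lambda$ and $[\Ff,\Ff]\subset\Ff$. Hence $\zeta\in\tau\bar\Lambda$, and therefore $\zeta\in\Lambda''$. So $\sum c_b\phi(\partial_b)\in\Lambda'$. Taking $e=e_1,\dots,e_r$ gives $\ell_\partial(v')\le\ell_\partial(v)$.

\step{4} Since $\ell_\vartheta\ge0$, after repeating Step 3 finitely often we have $m<10^{n+2}C_1$. Then $v_0-v_1\le C_2$ for a constant $C_2$. Fix an integer $C_3\gg C_2+C$. Suppose that a coordinate $x_i$ cutting out $E$ has $v(x_i)>C_3$. Let $\phi$ be the Taylor expansion of the substitution $x_i\mapsto x_i+s\tau$, where $v(\tau)=C_3$. As in \eqref{eq: chain}, we get $\vartheta_i\in\Lambda'$ and then $\Lambda\subset\Lambda'$. Also $\phi(\partial_b)-\partial_b\in\Lambda$. So $\ell_\partial$ and $\ell_\vartheta$ do not increase, the bound $C_2$ persists, and $v'(x_i)=C_3$. After at most $n$ such substitutions, $A_X(v)=A_{X,E}(v)+v(E)$ is bounded. This proves $(*)$.
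\end{proof}

\subsection{Extracting lc places}

\begin{lem}\label{lem: lct}
Let $v$ be a divisorial valuation and $x$ a point in the closure of its center. Let $v_m$ be a divisorial valuation that computes the lc threshold of $\fa_m:=\fa_m(v)$ at $x$, normalized by $v_m(\fa_m)=m$. Then $A_X(v_m)\le A_X(v)$. For every $\eta>0$ and sufficiently divisible $m$, we have $A_D(v_m)\le A_D(v)+\eta$.
\end{lem}
\begin{proof}
The first assertion is clear. Shrink $X$ to a small affine neighborhood of $x$. Let $W$ be a log resolution of $\fa_m$ on which $v$ and $v_m$ appear. Let $Z$ be the divisor of $\fa_m$, and let $B$ be the reduced sum of $Z$ and the exceptional divisors. Put $c=A_X(v)+A_D(v)$ and $M=-\frac cmZ$.

Since $c/m$ is at least the threshold, $\sigma_{v_m}(K_W+B+M)=0$ over $X$. By Theorem \ref{thm: fixed}, $\sigma_{v_m}\big(\sum_{P\subset B}A_D(P)P+M\big)=0$. So there are $\Rr$-principal divisors $\Theta\ge0$ on $X$ with $v(\Theta)\ge c-A_D(v)$ and with $v_m(\Theta)$ arbitrarily close to $c-A_D(v_m)$. Hence
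$$c-A_D(v_m)\ge(c-A_D(v))\,v_m(\fa_\bullet).$$
By Lemma \ref{lem: approx}(1), $v_m(\fa_\bullet)$ tends to $1$.
\end{proof}

The use of bounded complements in the next proof follows \cite{Xu20}.

\begin{prop}\label{prop: extract}
Let $T$ be an lc center. Then there is a prime divisor $F$ over $X$ with center $T$ and $A_D(F)=0$ that has the following property. Put $c=\max\{0,A_X(F)-1\}$, and let $T'$ be the non-klt locus of $(X,\fa_\bullet(F)^c)$. Then $T'\subsetneq T$, and $T'$ is a finite union of lc centers. In particular, $F$ appears on a crepant model of $X\setminus T'$ as the preimage of $T\setminus T'$.
\end{prop}
\begin{proof}
Let $\fm$ be the maximal ideal at the generic point $x$ of $T$. Apply Lemmas \ref{lem: valuations}(2) and \ref{lem: lct} to an lc place with center $x$. We obtain divisorial valuations $v_j$ with center $x$, each computing the lc threshold of an ideal at $x$, such that
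$$v_j(\fm)\ge1,\qquad A_X(v_j)\le C,\qquad A_D(v_j)\to0.$$
Apply the boundedness of relative complements \cite[Theorem 1.8]{Bir19} to the extraction of $v_j$. It shows that $v_j$ is an lc place of a pair $(X,\frac1N\operatorname{div}f_j)$ that is lc at $x$, with $N$ independent of $j$. For a fixed $l\ge NC$, the valuation $v_j$ therefore computes the lc threshold of $\fc_j=(f_j)+\fm^l$.

Let $y=(y_1,\dots,y_e)$ lift a transcendence basis of the residue field at $x$, and put $\Bbbk=\Cc(y)$. The class of $f_j$ is a point $b_j$ of the finite-dimensional $\Bbbk$-space $\Oo_{X,x}/\fm^l$, in which we fix a basis. We may assume that the points $(b_j,\partial b_j/\partial y)$ lie on an irreducible $\Bbbk$-variety $S$, and that every proper closed subset of $S$ contains only finitely many of them. Take a log resolution of the family of ideals $\fc_j\fm$ over an open subset of the closure of $\{b_j\}$. After passing to a subsequence, $v_j$ is monomial along the fiber over $b_j$ of one fixed stratum, which is cut out by divisors that compute the threshold.

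Let $z$ be fiberwise logarithmic coordinates along this stratum. By the chain rule, the coefficients of $\xi$ with respect to $d\log z(\cdot,b_j)$ and $dy$ are specializations of fixed rational functions on the family over $S$. The Newton polyhedra of their numerators and denominators are the same on all general fibers. So, for $j\gg0$, $A_D(v)$ and $v(\fm)$ are given on the cone of monomial valuations by rational piecewise linear functions that do not depend on $j$. The infimum of the first function on $\{v(\fm)\ge1\}$ is $0$, so it is attained at a rational point. This gives $F$.

Since $F$ computes an lc threshold at $x$, the threshold of $\fa_\bullet(F)$ at $x$ is $A_X(F)>c$. So $T'\subsetneq T$. Apply Lemma \ref{lem: lct} to $F$ and a generic point $x'$ of $T'$. A limit point $w$ of the $v_{m!}$ satisfies $A_D(w)=0$, $A_X(w)\le c$ and $w(\fa_\bullet(F))\ge1$. Its center lies in $T'$ and specializes to $x'$, so it equals $x'$. The last assertion follows from \cite[Corollary 1.4.3]{BCHM10}.
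\end{proof}

\subsection{Bott vanishing}

\begin{defn}\label{defn: stratum}
A \emph{stratum} $(E,V)$ consists of a reduced divisor $E=S_1+\dots+S_k$ whose components are lc places, and of a component $V$ of $\bigcap S_i$ at whose generic point $(X,E)$ is snc. We allow $(E,V)=(0,X)$.

Since $D$ is lc, the map $\xi\colon\Omega^r_X(\log E)\to\Oo_X(D)$ is surjective at the generic point of $V$, and $V$ is an lc center unless $V=X$. The logarithmic vector fields tangent to $\Ff$ induce a foliation on $V$. Let $\rho$ be its rank. Let $X\setminus\Sigma$ be the open set where $(X,E)$ is snc and $\Oo_X(D)$ is generated by the values of $\xi$ on products of $\rho$ regular and $r-\rho$ logarithmic $1$-forms. Then $V\not\subset\Sigma$. We define $\Sigma^*$ as in Proposition \ref{prop: finite}.
\end{defn}

\begin{prop}\label{prop: bott}
Let $(E,V)$ be a stratum, and let $f\colon X\to Z$ be the contraction of a $D$-negative flip. Assume that the flipping locus meets $V$, does not contain $V$, and is disjoint from $V\cap\Sigma^*$. Then $L:=K_X+E-D\equiv_Z0$.
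\end{prop}

\begin{proof}
Suppose not. Let $z\in Z$ be the image of a closed point of $V$ in the flipping locus. Shrink $Z$ to an affine neighborhood of $z$.

\step{1} We lift the foliation. The $\Zz$-graded ring $\bigoplus_{m\in\Zz}H^0(X,mL)$ is finitely generated. Its spectrum is a $\mathbb G_m$-torsor over $X$ in codimension one, and its closed orbit over $z$ is a fixed point. A multiple of $D$ is linearly equivalent to a non-zero multiple of $L$. So we may take an index one cover $\tilde Z=\Spec\tilde R$ of this spectrum, with $\tilde R$ again graded, on which $\Oo(D)$ has a homogeneous generator $h$ of non-zero degree. Let $\tilde V$ be a component of the closure of the preimage of $V$. It contains a fixed point $o$ over $z$.

Contraction with $\xi$ embeds $\Oo(L)$ in $\Omega^{n-r}(\log E)$ over the snc locus. There, the Lie derivative defines Bott's flat partial connection on $L$ along $\Ff$, possibly with poles. Let $\tilde\xi$ be $h^{-1}$ times the horizontal lift of $\xi$. It is homogeneous and defines a foliation of rank $r$ on $\tilde Z$. It is also regular, and logarithmic along $E$. Indeed, if $\omega$ is a local generator of $L$, then up to sign the vertical part of $\tilde\xi$ is the multivector dual to the logarithmic form $d\omega$.

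The foliation induced on $\tilde V$ still has rank $\rho$. To see this, let $\partial$ be a logarithmic vector field tangent to $\Ff$ that restricts to zero on $V$. On $\Omega^1(\log E)|_V$, its Lie derivative is linear, kills the regular forms, and takes all forms to regular ones. So it is nilpotent, and it acts by zero on $L|_V$.

\step{2} We take a limit of leaves. Fix an integer $\mu\gg0$. At a general point $p\in\tilde V$, let $I_p$ be the ideal of the formal leaf in $\tilde V$, and put $\fb_k(p)=\sum_{i+\mu j\ge k}\fm_p^iI_p^j$. These ideals come from a monomial valuation with weights $1$ and $\mu$. A logarithmic frame of the foliation can be chosen in which $r-\rho$ fields vanish on $\tilde V$. Those fields have $\ell\le0$, and the other $\rho$ have $\ell\le1$. So the filtration $\fb_\bullet=\fb_\bullet(p)$ of $\tilde R$ has the following properties.
\begin{enumerate}
\item $\fb_1=\fm_p$, $I_{\tilde V}\subset\fb_\mu$, and $\dim\tilde R/\fb_k\le k^\rho$ for $k\le\mu$.
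\item $\tilde\xi$ has order $\le\rho$, and every derivation of $\tilde R$ has order $\le\mu$.
\item For a fixed finite map $\tilde Z\to\mathbb A^{n+1}$, the norm of each element of $\fb_{k\mu}$ vanishes to order $\ge k$ at the image of $p$.
\end{enumerate}
These conditions are closed in products of Hilbert schemes of points. For each $N$, the closure of the set of tuples $(p,\fb_1(p),\dots,\fb_N(p))$ is $\mathbb G_m$-invariant and proper over $\tilde V$. By Borel's theorem, its fiber over $o$ has a non-empty projective fixed locus. A point of the inverse limit of these loci is a filtration $\fb_\bullet$ by homogeneous ideals that satisfies (1)--(3) with $p=o$.

By (3), Lemma \ref{lem: shilov} applies. It gives a valuation $w$ with $w(\fb_k)\ge k$ and $\ell_{\tilde\xi}(w)\le\rho$. The restriction $v=w|_K$ has finite log discrepancy and is centered over $z$.

\step{3} We count functions. In this step $C$ denotes constants independent of $\mu$. Fix $m$ with $-mD$ very ample over $Z$, and finitely many sections of it that define the embedding. Let $s$ be one of them that does not vanish at the center of $v$. Then $\tilde s:=sh^m\in\tilde R$ is homogeneous of non-zero degree. Testing $\tilde\xi$ on functions in $K$ gives
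$$A_D(v)+w(\tilde s)/m\le\ell_{\tilde\xi}(w)\le\rho.$$
So $A_D(v)\le\rho$ and $w(\tilde s)\le m\rho$. By (1), $v(I_V)\ge\mu-C>0$. Thus $v$ is centered in $V\cap f^{-1}(z)$, and hence outside $\Sigma^*$. By Proposition \ref{prop: finite}, $v(I_\Sigma)\le C$.

The chart $\{s\ne0\}$ has finitely many affine coordinates $x$, each with $\tilde sx\in\tilde R$. By the definition of $\Sigma$, we can find coordinates $x_1,\dots,x_\rho$ and forms $\eta_j$ such that
$$J:=\xi(dx_1\wedge\dots\wedge dx_\rho\wedge\eta_{\rho+1}\wedge\dots\wedge\eta_r)\quad\text{has}\quad v(J)+v(D)\le C.$$
Here each $\eta_j$ is the differential of a coordinate, or the logarithmic differential of a local equation of a multiple of some $S_i$. Replacing $x_i$ by a variable function and dividing by $J$ defines a derivation $\partial_i$. It satisfies $\partial_ix_j=\delta_{ij}$ and lowers $v$ by at most $C$. Hence $v(P(x_1,\dots,x_\rho))\le C\deg P$ for every polynomial $P\ne0$.

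Consider the span of the elements $\tilde s^jP(x_1,\dots,x_\rho)\in\tilde R$ with $\deg P\le j\le e$. It is a graded subspace of dimension $\binom{e+\rho+1}{\rho+1}$. Its non-zero homogeneous elements have $w<Ce$, for some integer $C$. So it meets the homogeneous ideal $\fb_{Ce}$ trivially. By (1), $\binom{e+\rho+1}{\rho+1}\le(Ce)^\rho$ whenever $Ce\le\mu$. This is false for large $e$ and $\mu$.
\end{proof}

\section{Existence of minimal models and MMP with scaling}\label{sec: termination}

In this section we prove the following theorem.

\begin{thm}\label{thm: termination}
Let $X$ be projective and $\Qq$-factorial klt, and let $G$ be pseudo-effective. Assume that either $G=K_t$ is uniformly klt, or $G=D$ for an lc foliated pair $(X,D)$. Then every $G$-MMP with scaling of an ample divisor $H$ terminates.
\end{thm}

Suppose that $X_0\dashrightarrow X_1\dashrightarrow\cdots$ is an infinite such MMP. Then $\lambda_i\to0$ by Theorem \ref{thm: run}. We freely discard finitely many steps and renumber. In the first case of the theorem we put $D=K_\Ff$. The next two lemmas adapt the argument of \cite[Section 3.1]{OAI26} to subvarieties.

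\begin{lem}\label{lem: countable}
Let $W$ be smooth and projective. Let $W\to X_0$ be a morphism such that every $X_0\dashrightarrow X_i$ is an isomorphism at the image of the generic point. For a divisorial valuation $u$ on $W$, put $e_i(u)=u(\overline{G_0}-\overline{G_i})$.
\begin{enumerate}
\item For every integer $s>0$ there is an ideal $\Jj_s$ on $W$ such that, for $i\gg0$ and all $u$,
$$u(\Jj_s)\le se_i(u)\le u(\Jj_s)+A_W(u).$$
\item Only countably many numbers are limits of sequences $e_{i_j}(u_j)$ in which $i_j\to\infty$, the $u_j$ are $\Zz$-valued, and $A_W(u_j)$ is bounded.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Phi_j=\overline{G_j}-\overline{G_{j+1}}$. Consider the pullbacks to models of $W$ of
$$N_i:=\overline{G_0+\lambda_iH_0}-\overline{G_i+\lambda_iH_i}=\sum_{j<i}(1-\lambda_i/\lambda_j)\Phi_j.$$
They are effective and increasing, and $u(N_i)\le e_i(u)\le\lim_ku(N_k)$. As $-N_i$ is nef over $W$, subadditivity gives $u(\Jj(sN_i))\le su(N_i)$. By definition, $su(N_i)\le u(\Jj(sN_i))+A_W(u)$.

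Since $G_i+\lambda_iH_i$ is nef, vanishing and Castelnuovo--Mumford regularity give one line bundle that makes all the ideals $\Jj(sN_i)$ globally generated. So this decreasing sequence of ideals stabilizes, which proves (1).

For (2), define $W$ and all $\Jj_s$ over a countable algebraically closed field $k_0$. The values $u_j(h)$ are bounded for each $h$. So a subsequence of the $u_j$ converges pointwise on $k_0(W)$. The limit is $\Zz$-valued and has finite log discrepancy. Blowing up its center repeatedly shows that it is trivial or divisorial, so there are countably many possibilities for it. It determines $\lim_ju_j(\Jj_s)$ for all $s$. By (1), it therefore determines $\lim e_{i_j}(u_j)$.
\end{proof}

A \emph{derived sequence} $Y_0\dashrightarrow Y_1\dashrightarrow\cdots$ is a sequence of steps obtained from $(X_i)$ by finitely many operations of the following kinds:
\begin{itemize}
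\item discarding finitely many steps;
\item removing a closed set near which all steps are isomorphisms;
\item when $(X,D)$ is lc and $G=D$, lifting to a crepant model by Lemma \ref{lem: lift}.
\end{itemize}
For every $i\gg0$, some $Y_{j(i)}$ is projective and crepant over an open subset of $X_i$. So Lemma \ref{lem: countable} applies to derived sequences, after discarding finitely many steps. All but finitely many of their steps are flips. We call a subvariety of $Y_0$ \emph{persistent} if all steps are isomorphisms at its generic point. A subscript $j$ denotes the birational transform on $Y_j$.

\begin{lem}\label{lem: criterion}
Let $(Y_j)$ be a derived sequence. Let $(E,V)$ be $(0,Y_0)$ or a stratum with $V$ persistent, and let $W$ be a smooth projective model of $V$. Let $T\subsetneq V$ be a closed set near which all steps are isomorphisms. Assume the following for all $j$.
\begin{enumerate}
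\item $(Y_j,E_j)$ is dlt along $V_j\setminus T$.
\item The log discrepancy function $A_j$ of $(K_{Y_j}+E_j)|_{V_j\setminus T}$ satisfies $A_j\ge\epsilon A_W$, with $\epsilon>0$ independent of $j$.
\end{enumerate}
Then the exceptional locus of the $j$-th step misses $V_j$ for $j\gg0$.
\end{lem}
\begin{proof}
We may assume that $\dim V>0$. Write $G=\sum_{l=1}^qc_lG^l$, where the $c_l$ are linearly independent over $\Qq$, and the $G^l$ are integral combinations of $K_{Y_0}$ and $D$ that are Cartier on $Y_0$. We take $q=1$ unless $G=K_t$ with $t$ irrational. In that case $V=Y_0$, and we take multiples of $K_{Y_0}$ and $K_\Ff$. Put
$$y_j(u)=\big(u(\overline{G^l_0}-\overline{G^l_j})\big)_l\in\Rr^q,\qquad\text{so that}\quad e_j(u)=c\cdot y_j(u).$$
If $A_j(u)$ is bounded, then so are $A_W(u)$, $e_j(u)$ and $A_j(u)-A_0(u)$. Hence $y_j(u)$ is bounded too.

Let $p\in V_j\setminus T$ be a closed point. The classes of $K_{Y_j}$, $D_j$ and the components of $E_j$ generate a finite subgroup of the local class group at $p$. Take the corresponding abelian quasi-\'etale cover, which has a single point $o$ over $p$. The preimage $\tilde V$ of $V_j$ is the minimal lc center at $o$ of the pullback of $(Y_j,E_j)$. So it is normal and has rational singularities \cite{Kaw98}. It is also a complete intersection in a Gorenstein variety. Hence $\tilde V$ is Gorenstein klt, and $A_{\tilde V}(w)=A_j(u)$ for $u=w|_{\Cc(V)}$.

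The Galois group acts on semi-invariant generators of the pullbacks of the $G_j^l$ through a finite subgroup $\Lambda_p\subset(\Rr/\Zz)^q$. The order of $\Lambda_p$ bounds the indices of the $G_j^l$ at $p$. The entries of $y_j(u)$ are the values of $w$ on the quotients of local equations of $G_0^l$ by those of $G^l_j$. These quotients are semi-invariant functions on $\tilde V$.

Suppose that the orders of the $\Lambda_p$ are unbounded. Along a sequence of points $p_j$ with $j\to\infty$, they converge to a closed subgroup that contains a circle. Fix $\alpha$ on this circle, and apply Theorem \ref{thm: phase} to group elements whose angles tend to $\alpha$. We obtain $\Zz$-valued valuations $u_j$ with $A_j(u_j)$ bounded. After passing to a subsequence, $y_j(u_j)\to y$, where $y\equiv\ell\alpha\pmod{\Zz^q}$ for an integer $\ell\ne0$. By Lemma \ref{lem: countable}(2), $c\cdot y$ lies in a fixed countable set. Since $c$ is not orthogonal to the rational direction of the circle, this leaves only countably many possibilities for $\alpha$. This is a contradiction.

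So the indices are bounded. For $\Zz$-valued $u$ centered on $V_j\setminus T$, the vectors $y_j(u)$ therefore lie in a fixed lattice. Suppose that infinitely many exceptional loci meet $V_j$, at points $p_j$. Theorem \ref{thm: phase} with $\gamma_j=1$ gives $\Zz$-valued valuations $u_j$ centered at $p_j$ with $A_j(u_j)$ bounded. The numbers $e_{j+1}(u_j)-e_j(u_j)$ are positive, and they tend to $0$ by Lemma \ref{lem: countable}(1). If $q=1$, this contradicts the bound on the indices.

If $q=2$, we take $u_j$ as above when the $j$-th step is $K$-positive or $K$-trivial. When it is $K$-negative, we take $u_j$ from a point of the flipped locus in $Y_{j+1}$ instead. Then both $A_j(u_j)$ and $A_{j+1}(u_j)$ are bounded. So $y_{j+1}(u_j)-y_j(u_j)$ takes finitely many values, and we have the same contradiction.
\end{proof}

\begin{prop}[Special termination]\label{prop: special}
Assume that $(X,D)$ is lc and $G=D$. Let $(E,V)$ be a stratum on a derived sequence $(Y_j)$, with $V$ persistent. Then the exceptional locus of the $j$-th step misses $V_j$ for $j\gg0$.
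\end{prop}
\begin{proof}
We use induction on $\dim V$. If $V$ is a point, there is nothing to prove.

\step{1} Let $T_j\subset Y_j$ be finite unions of lc centers that correspond to each other wherever the steps are isomorphisms. We claim that, for $j\gg0$, their components are persistent and $T_{j+1}$ is the transform of $T_j$.

Indeed, $A_D$ increases strictly over the exceptional locus of a step. So $Y_j\dashrightarrow Y_0$ is an isomorphism at the generic point of every lc center. The transforms of the $T_j$ on $Y_0$ therefore form a decreasing sequence of closed sets, which stabilizes.

\step{2} We show that the exceptional loci eventually miss any persistent lc center $T\subsetneq V$. We use a second induction, on $\dim T$.

Take $F$ as in Proposition \ref{prop: extract}, and form the locus $T'$ on each $Y_j$ with this $F$. The proof of that proposition shows that each of these loci is a finite union of lc centers. By Step 1 and the second induction, the steps are eventually isomorphisms near $T'$. We remove $T'$.

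Now extract $F$ and apply Lemma \ref{lem: dlt} to $E+F$. On the resulting crepant model, the preimage of $T$ is a union of components of the dlt boundary. It meets the transform of $V$ in a union of strata of dimension less than $\dim V$. One of them, $V'$, maps onto $T$, and it is persistent for the lifted sequence. By the first induction, the lifted steps are eventually isomorphisms near $V'$. So $\overline{D_j}-\overline{D_{j+1}}$ pulls back to zero on $V'$ for $j\gg0$. Its support is the whole preimage of the exceptional locus, which therefore misses the transform of $T$.

\step{3} By Proposition \ref{prop: finite} and Lemma \ref{lem: intersection}, $V_j\cap\Sigma_j^*$ is a finite union of lc centers, and it is different from $V_j$. By Steps 1 and 2, we may assume that this set is the same closed set $T$ for all $j$, and that all steps are flips that are isomorphisms near $T$.

The model in Lemma \ref{lem: dlt} extracts only divisors centered in $\Sigma_j^*$. Since $Y_j$ is $\Qq$-factorial, it follows that $(Y_j,E_j)$ is dlt along $V_j\setminus T$. So the adjunction pair on $V_j\setminus T$ is klt. By Proposition \ref{prop: bott}, every flip that meets $V_j$ is $(K_{Y_j}+E_j)$-negative. Hence $A_j\ge A_0\ge\epsilon A_W$, and Lemma \ref{lem: criterion} applies.
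\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: termination}]
If $G=K_t$ is uniformly klt, then Lemma \ref{lem: valuations}(1) gives $A_{X_i}\ge A_{G_i}\ge A_{G_0}\ge\epsilon A_{X_0}$. So Lemma \ref{lem: criterion} applies with $V=X_0$ and $T=\emptyset$. In the other case, we apply Proposition \ref{prop: special} to the stratum $(0,X_0)$. Either way the exceptional loci are eventually empty, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: mmp}]
Combine Theorems \ref{thm: run} and \ref{thm: termination}.
\end{proof}

\section{Finiteness of ample models}\label{sec: finiteness}

We now pass from termination to finiteness by the compactness argument of \cite[Section 5]{CLMSX25}.

\subsection{Varying the parameter}

\begin{lem}\label{lem: local}
In the setting of Theorem \ref{thm: main}, assume that $X$ is $\Qq$-factorial, and let $t_0\in I$. Then there is $\epsilon>0$ with the following properties.
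\begin{enumerate}
\item If $t_0$ is rational, then on each of $(t_0-\epsilon,t_0)\cap I$ and $(t_0,t_0+\epsilon)\cap I$ the divisors $K_t$ have a common $\Qq$-factorial klt minimal model.
\item If $t_0$ is irrational, then $(t_0-\epsilon,t_0+\epsilon)\subset I$, and they have a common $\Qq$-factorial klt minimal model on this whole interval.
\end{enumerate}
\end{lem}
\begin{proof}
Let $X\dashrightarrow Y$ be a minimal model of $K_{t_0}$ given by Theorem \ref{thm: mmp}. This map is $K_t$-negative for $t$ in a closed neighborhood $[t_-,t_+]$ of $t_0$ in $[0,1]$, with $t_\pm$ rational. For these $t$, the divisor $K_t$ is lc on $Y$, and it is uniformly klt if $t<1$.

(1) Take $t'\in I$ very close to $t_0$, with $t_0<t'<t_+$. The other side is symmetric. By Theorem \ref{thm: termination}, a $K_{t'}$-MMP on $Y$ ends with a minimal model $Y'$. On $Y$, the positive degrees of $K_{t_0}$ on curves are bounded away from zero. So Lemma \ref{lem: length}, applied to $K_{t_+}$, shows that the first step is $K_{t_0}$-trivial. This step preserves the nefness and the Cartier index of $K_{t_0}$, and it keeps $K_{t_+}$ lc. By induction, all steps are $K_{t_0}$-trivial. Hence $Y'$ is a minimal model of $K_t$ for all $t\in(t_0,t']$.

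(2) Suppose that $K_t$ is not nef on $Y$, with $t$ close to $t_0$. If $t<t_0$, then the cone theorem for $K_Y$ gives a curve $C$ with $K_t\cdot C<0$ and $K_Y\cdot C\ge-2n$. If $t>t_0$ and $t\in I$, then Theorem \ref{thm: run} and Lemma \ref{lem: length} give a curve with $K_t\cdot C<0$ and $K_{t_+}\cdot C\ge-3n$. Since $K_{t_0}\cdot C\ge0$, the pair $(K_Y\cdot C,K_\Ff\cdot C)$ lies in a finite subset of $\Qq^2\setminus\{0\}$. As $t_0$ is irrational, $K_{t_0}\cdot C>0$. This is a contradiction when $t$ is close enough to $t_0$.

So $Y$ is a minimal model of $K_t$ for all $t$ near $t_0$ with $t<t_0$ or $t\in I$. In particular $I$ is not a point, and the next lemma shows that $t_0$ lies in its interior.
\end{proof}

\begin{lem}\label{lem: one}
If $X$ is $\Qq$-factorial and $I$ is not a point, then $1\in I$.
\end{lem}
\begin{proof}
Suppose that $\tau=\max I<1$. Let $X\dashrightarrow Y$ be a minimal model of $K_\tau$ given by Theorem \ref{thm: mmp}. Since $K_t$ is pseudo-effective for some $t<\tau$, the divisor $K_Y+NK_\tau$ is pseudo-effective on $Y$ for some $N>0$.

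By \cite[Theorem 1.3]{CP19}, if $(W,\Delta)$ is a log smooth lc $\Qq$-pair with $K_W+\Delta$ pseudo-effective, then every quotient of its orbifold cotangent bundle has pseudo-effective determinant. In particular, $K_{\Ff_W}+\Delta$ is pseudo-effective. Apply this on a resolution of $Y$, with $\Delta$ the sum of the exceptional divisors and a general ample divisor whose class is close to $NK_\tau$. It follows that $K_\Ff+NK_\tau$ is pseudo-effective on $Y$. So $K_t$ is pseudo-effective on $Y$ for $t$ slightly larger than $\tau$. For such $t$ the map $X\dashrightarrow Y$ is $K_t$-negative. Hence $t\in I$, a contradiction.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm: main}]
After a small $\Qq$-factorialization, we may assume that $X$ is $\Qq$-factorial. By Lemma \ref{lem: local}(2), the endpoints of $I$ are rational. Cover $I$ by finitely many of the neighborhoods in Lemma \ref{lem: local}, shrunk to have rational endpoints. Subdivide $I$ at these endpoints and at the rational centers. Together with Theorem \ref{thm: mmp}, applied at the points $t_i$, this gives (1).

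Suppose that $K_\lambda$ is big. Then $t_m=1$ by Lemma \ref{lem: one}, and $K_t$ is big on $(t_1,1)$ by convexity. Let $\mathcal P\in\Pi^\circ$, and let $t<1$ be a point of the closure of $\mathcal P$ at which $K_t$ is big. The map $X\dashrightarrow X_{\mathcal P}$ does not decrease the log discrepancies of $K_t$. So $K_t$ is nef, big and uniformly klt on $X_{\mathcal P}$. By Theorem \ref{thm: boundary} it is semi-ample there, and the contraction that it defines is the ample model of $K_t$.

If $\mathcal P$ is an open interval and $t\in\mathcal P$, then the curves contracted are exactly those on which both $K_{X_{\mathcal P}}$ and $K_\Ff$ vanish. So the contraction does not depend on $t\in\mathcal P$, which proves (2). The same curves are contracted at the endpoints of $\mathcal P$, and the rigidity lemma gives (3).
\end{proof}

\end{document}
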